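\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\jj}{\mathbf{j}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[A sharp inequality for all eigenvalues of surfaces]{A sharp isoperimetric inequality for all Steklov and Laplace eigenvalues of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the area normalized $k$-th Laplace eigenvalue of a closed Riemannian surface $M$ is at most $8\pi(k+1)-4\pi\chi(M)$, and that the same bound holds for the perimeter normalized Steklov eigenvalues of its subdomains. On the connected sum of $h$ projective planes, the bound is sharp for every $k\ge h$. In particular, the supremum on the Klein bottle is $8\pi(k+1)$ for all $k\geq 2$, and it is not attained. On orientable surfaces, we extend the Yang--Yau inequality to all eigenvalues, with the optimal growth $8\pi k$.
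\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected Riemannian surface, orientable or not, and let $\Om\subseteq M$ be a connected open set with Lipschitz boundary. The case $\Om=M$ is allowed. Given bounded non-negative weights $\rho$ on $\Om$ and $\Theta$ on $\partial\Om$, not both zero, we study the problem
\[
\begin{cases}
-\Delta u=\lambda\rho u&\text{in }\Om,\\
\frac{\partial u}{\partial n}=\lambda\Theta u&\text{on }\partial\Om.
\end{cases}
\]
We gather the weights in the measure $\mu=\rho\,dA_{\lfloor\Om}+\Theta\,d\sigma_{\lfloor\partial\Om}$, of total mass $|\mu|$. The eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ are
\[
\lambda_k(\Om,\mu)=\inf_{U}\ \sup_{u\in U\setminus\{0\}}\frac{\int_\Om|\nabla u|^2dA}{\int u^2d\mu},
\]
where $U$ runs over the $(k+1)$-dimensional subspaces of $H^1(\Om)$. For $\rho=0$, $\Theta=1$ these are the Steklov eigenvalues $\sigma_k(\Om)$. For $\Om=M$, $\rho=1$ they are the Laplace eigenvalues $\lambda_k(M,g)$.

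Our main result bounds all of them in terms of the Euler characteristic $\chi(M)$.

\begin{thm}\label{main}
For every $k\ge1$,
\begin{equation}\label{eq:main}
|\mu|\,\lambda_k(\Om,\mu)\le 8\pi(k+1)-4\pi\chi(M).
\end{equation}
The inequality is strict if $k\ge2$ or if $\Om\ne M$.
\end{thm}

A compact surface with boundary becomes a subdomain of a closed one when its boundary circles are capped with disks. For an orientable surface $\Om$ of genus $\gamma$ we thus get $|\partial\Om|\sigma_k(\Om)<8\pi(k+\gamma)$, whatever the number of boundary components.

The search for such bounds goes back to Weinstock's inequality $|\partial\Om|\sigma_1(\Om)\le2\pi$ for simply connected planar sets \cite{Wei}. Hersch, Payne and Schiffer \cite{HPS} extended it to $|\partial\Om|\sigma_k(\Om)\le 2\pi k$ (see \cite{Vin} for its strictness), and Karpukhin \cite{Kar17} obtained the bound $2\pi(k+\gamma+b-1)$ for orientable surfaces with $b$ boundary components. Bucur and Nahon \cite{BN} showed that oscillations of the boundary can produce a prescribed weight $\Theta$, so that the optimal constant only sees the conformal structure. If $b$ is free, small holes also produce interior weights. Girouard and Lagac\'e \cite{GL} and Girouard, Karpukhin and Lagac\'e \cite{GKL} proved in this way that
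\[
\Sigma_k(M)=\sup_{g,\,\Om}\,|\partial\Om|\,\sigma_k(\Om)\qquad\text{and}\qquad\Lambda_k(M)=\sup_g\,|M|_g\,\lambda_k(M,g)
\]
coincide. Weinstock's problem with no restriction on the boundary is therefore the classical problem of finding $\Lambda_k(M)$.

For $k\ge2$, this number was, to our knowledge, known for two surfaces only. The equality $\Lambda_k(\Sp^2)=8\pi k$ is due to Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP1}, after the cases $k\le3$ were settled in \cite{Her,Nad02,Pet,NS}. The equality $\Lambda_k(\R\PP^2)=4\pi(2k+1)$ is due to Karpukhin \cite{Kar21}, after \cite{LY,NP}. Both proofs combine the existence theory for maximal metrics with the special structure of harmonic maps defined on the $2$-sphere. On general surfaces, Korevaar \cite{Kor} proved $\Lambda_k\le C(\gamma+1)k$, answering a question of Yau, and Hassannezhad \cite{Has} improved this to $Ak+B\gamma$, with non-sharp constants. The explicit bound $8\pi k\lfloor\frac{\gamma+3}2\rfloor$ is proved in \cite{KNPP2}, together with a non-orientable version, which reads $32\pi k$ for the Klein bottle.

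Theorem \ref{main} contains the inequalities of \cite{KNPP1} and \cite{Kar21}, and its proof does not use them. It also solves the problem on every non-orientable surface, for all but finitely many $k$.

\begin{thm}\label{sharp}
Let $M$ be the connected sum of $h\geq1$ projective planes. For every $k\ge h$,
\[
\Sigma_k(M)=\Lambda_k(M)=8\pi k+4\pi h.
\]
If moreover $k\ge2$, neither supremum is attained.
\end{thm}

The value is reached in the limit by metrics which split into $h$ round projective planes and $k-h$ round spheres. For the Klein bottle ($h=2$), the value $\Lambda_1\approx13.365\pi$ is known from \cite{JNP,EGJ,CKM}, so all the numbers $\Lambda_k$ are now determined.

For orientable surfaces, \eqref{eq:main} can be refined when $k$ is smaller than the genus.

\begin{thm}\label{orient}
Let $M$ be orientable, of genus $\gamma$. For every $k\ge1$,
\begin{equation}\label{eq:YY}
|\mu|\,\lambda_k(\Om,\mu)\le8\pi\Big(k+\gamma-\Big\lfloor\frac{\gamma}{k+1}\Big\rfloor\Big).
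\end{equation}
If moreover $k\ge\gamma$, then
\begin{equation}\label{eq:two}
8\pi(k+c\gamma)\le\Lambda_k(M)\le8\pi(k+\gamma),\qquad c=\frac{\pi}{\sqrt3}-1=0.813\dots
\end{equation}
\end{thm}

For $k=1$, \eqref{eq:YY} is the bound $8\pi\lfloor\frac{\gamma+3}{2}\rfloor$ of Yang and Yau \cite{YY}. We do not find the exact value of $\Lambda_k$ on orientable surfaces of positive genus, but the ratio of the two bounds in \eqref{eq:two} is less than $1.11$. On the torus, Kao, Lai and Osting \cite{KLO} conjectured that the lower bound is the exact value. The upper bound exceeds it by less than $5$, for every $k$.

The proof is by explicit test functions. In Section \ref{s2} we build a family of maps whose Rayleigh quotients are all controlled by the degree of a line bundle. In Section \ref{s3} we show that one of these maps is orthogonal to the first $k$ eigenfunctions, and deduce the upper bounds. Section \ref{s4} contains the examples which show sharpness, and some extensions.

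\section{The weighted problem and holomorphic test functions}\label{s2}

The map $H^1(\Om)\to L^2(\mu)$ is compact, so there are eigenfunctions $u_0,u_1,\dots$, orthonormal in $L^2(\mu)$, with $u_0$ constant. We shall use that
\begin{equation}\label{eq:var}
\int_\Om|\nabla u|^2dA\ge\lambda_k(\Om,\mu)\int u^2d\mu\quad\text{ if }\int uu_j\,d\mu=0\text{ for }0\le j\le k-1.
\end{equation}
The same holds for vector-valued $u$, by summing over the components.

The upper bounds come from two facts.
\begin{itemize}
\item Let $s,t$ be holomorphic sections of a line bundle of degree $d$, and measure them with a metric whose curvature is proportional to $\mu$. Then the Rayleigh quotient of the map $(|s|^2-|t|^2,2\bar st)$ is at most $8\pi d/|\mu|$. There is no need to divide this map by its norm.
\item Since the map is not normalized, the conditions in \eqref{eq:var} are quadratic in $(s,t)$. They can be solved as soon as there are $k+1$ independent sections.
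\end{itemize}
Normalized products of holomorphic sections are the test functions of \cite{YY} and of Bourguignon, Li and Yau \cite{BLY}. Prescribing the curvature is the device behind the Aharonov--Casher zero modes \cite{AC}. In the non-orientable case we replace complex numbers by quaternions. This amounts to using the twistor fibration $\CC\PP^3\to\Sp^4$, whose role for minimal surfaces was shown by Bryant \cite{Bry}; twistor lifts are also central in \cite{Kar21}.

We treat both cases together, with the following notation. If $M$ is orientable, we fix an orientation, let $X$ be the Riemann surface $M$, and set $\F=\CC$. If not, $X$ is the orientation double cover with the lifted metric, and $\F=\HH=\CC\oplus\CC\jj$. In this second case the deck transformation $\iota$ is an antiholomorphic isometry of $X$. In both cases $X$ is connected, and we write $a=\dim_\R\F\in\{2,4\}$.

\begin{defn}
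If $M$ is orientable, every holomorphic line bundle $L$ on $X$ is called admissible, and we set $E(L)=8\pi\deg L$.

If $M$ is not orientable, $L$ is called admissible if it carries a smooth bundle map $J$ covering $\iota$, antilinear on the fibres, with $J^2=-1$, and such that $s^*=J\circ s\circ\iota$ is holomorphic for every local holomorphic section $s$. We then set $E(L)=4\pi\deg L$.
\end{defn}

The next lemma is classical (see for instance \cite{BHH}); we include a proof.

\begin{lem}\label{exist}
If $M$ is not orientable, there is an admissible bundle of every degree $d\equiv\chi(M)\pmod 2$.
\end{lem}

\begin{proof}
The maps $X\to\R^3$ which are odd under $\iota$ are the sections of a bundle of rank three over $M$. A generic one does not vanish. Hence there is a smooth map $\Xi:X\to\Sp^2=\CC\PP^1$ such that the line $\Xi(\iota x)\subset\CC^2$ is orthogonal to the line $\Xi(x)$. Let $L_0\subset X\times\CC^2$ be the bundle with fibres $\Xi(x)$, and
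\[
J(x,z_1,z_2)=(\iota x,-\bar z_2,\bar z_1).
\]
This map is antilinear and $J^2=-1$. It preserves $L_0$ and the connection on $L_0$ obtained by orthogonal projection of the trivial one. In complex dimension one, the $(0,1)$ part of a connection defines a holomorphic structure. As $\iota$ is antiholomorphic and $J$ is antilinear, this structure makes $L_0$ admissible.

Fix $x_0\in X$. For $n\in\mathbb Z$, the bundle $\mathcal O(nx_0+n\,\iota x_0)$ has the antilinear involution $\varphi\mapsto\overline{\varphi\circ\iota}$. Its tensor product $L_n$ with $L_0$ is therefore admissible, of degree $\deg L_0+2n$. The genus of $X$ is $1-\chi(M)$, so for large $n$ the Riemann--Roch theorem gives $\dim_\CC H^0(X,L_n)=\deg L_n+\chi(M)$. This dimension is even, because $s\mapsto s^*$ is antilinear and $s^{**}=-s$. Thus $\deg L_0\equiv\chi(M)\pmod 2$.
\end{proof}

Let $L$ be admissible and $W=H^0(X,L)$. We fix a smooth Hermitian metric on $L$. In the non-orientable case we make it $J$-invariant, by replacing $|v|^2$ with $|v|^2+|Jv|^2$. The function
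\[
\kappa=-2\Delta\log|e|^2,
\]
where $e$ is a local non-vanishing holomorphic section, does not depend on $e$. It is four times the curvature, so $\int_X\kappa\,dA=8\pi\deg L$. In the non-orientable case $\kappa$ is $\iota$-invariant, since $|e^*|=|e|\circ\iota$. In both cases, $\kappa$ is a function on $M$ and
\begin{equation}\label{eq:kappa}
\int_M\kappa\,dA=E(L).
\end{equation}

Given $s\in W$, $x\in X$ and a unit vector $e\in L_x$, we define $q_s\in\F$ as follows. If $\F=\CC$, we write $s(x)=q_se$. If $\F=\HH$, we write
\[
s(x)=be,\qquad s^*(x)=ce,\qquad q_s=b+c\jj .
\]
A change of $e$ multiplies all the $q_s$ on the left by the same unit complex number. Hence
\[
[s,t]=\overline{q_s}\,q_t
\]
is a well-defined smooth function $X\to\F$. If $\F=\HH$, then $s(\iota x)=-\bar c\,Je$ and $s^*(\iota x)=\bar b\,Je$. Replacing $(x,e)$ by $(\iota x,Je)$ thus replaces $q_s$ by $-\bar c+\bar b\jj=\jj q_s$, and leaves $[s,t]$ unchanged. So in both cases $[s,t]$ is a function on $M$. It is $\R$-bilinear in $(s,t)$, and $[t,s]=\overline{[s,t]}$. We set
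\[
P_{s,t}=\big([s,s]-[t,t],\,2[s,t]\big):M\to\R\times\F,\qquad p_{s,t}=[s,s]+[t,t].
\]
Then $|P_{s,t}|=p_{s,t}$. If $(s,t)\neq(0,0)$, this function has finitely many zeros.

\begin{lem}\label{point}
Let $P=P_{s,t}$ and $p=p_{s,t}$. On the set $\{p>0\}$, the map $F=P/p$ is real analytic in holomorphic charts, and
\[
|\nabla F|^2\le2\Delta\log p+\kappa .
\]
\end{lem}

\begin{proof}
For $z=(z_1,z_2)\in\F^2$, let
\[
\mathfrak h(z)=(|z_1|^2-|z_2|^2,\,2\bar z_1z_2),\qquad H(z)=\mathfrak h(z)/|z|^2 .
\]
We have $|\mathfrak h(z)|=|z|^2$. For a unit vector $\xi\in\R\times\F$, the real quadratic form $\xi\cdot\mathfrak h$ is therefore given by a symmetric operator of norm at most one. It follows that $|d\mathfrak h_z(v)|\le2|z||v|$. We view $\F^2$ as a Hermitian space, with $\CC$ acting on the left. Then $H$ is invariant under $\CC\setminus\{0\}$, so
\begin{equation}\label{eq:dH}
dH_z=0\ \text{ on }\CC z,\qquad |dH_z(v)|\le\frac{2|v|}{|z|}\ \text{ for }v\perp\CC z.
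\end{equation}

The inequality to be proved is conformally invariant, so we work with the flat metric of a holomorphic chart. Let $e$ be a local non-vanishing holomorphic section, and let $z=(q_s,q_t)/|e|$, where $q_s,q_t$ are computed with the unit vector $e/|e|$. The complex coordinates of $z$ are $s/e,\,t/e$, together with $s^*/e,\,t^*/e$ if $\F=\HH$. So $z$ is holomorphic, and
\[
F=H(z),\qquad p=|e|^2|z|^2 .
\]
The two partial derivatives of $z$ are $z'$ and $iz'$. If $v$ is the component of $z'$ orthogonal to $\CC z$, then \eqref{eq:dH} gives $|\nabla F|^2\le8|v|^2/|z|^2$. On the other hand,
\[
2\Delta\log p+\kappa=2\Delta\log|z|^2=8\,\frac{|z|^2|z'|^2-|\langle z',z\rangle|^2}{|z|^4}=8\,\frac{|v|^2}{|z|^2}.\qedhere
\]
\end{proof}

We now change the metric of $L$ in order to prescribe its curvature.

\begin{prop}\label{energy}
Let $\nu$ be a measure of the same form as $\mu$, with bounded weights of any sign, such that $\nu(M)=E(L)$. There exists $\psi\in H^1(M)\cap C^0(M)$ such that, for all $s,t\in W$, the functions $\Psi=e^\psi P_{s,t}$ and $f=|\Psi|=e^\psi p_{s,t}$ satisfy
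\begin{equation}\label{eq:energy}
\int_M|\nabla\Psi|^2dA+3\int_M|\nabla f|^2dA\le\int|\Psi|^2d\nu .
\end{equation}
\end{prop}

\begin{proof}
By the trace theorem, $\nu\in H^{-1}(M)$. In view of \eqref{eq:kappa}, the equation
\begin{equation}\label{eq:psi}
-2\Delta\psi=\nu-\kappa\,dA
\end{equation}
has a solution $\psi\in H^1(M)$. It is continuous, because the Green function has a logarithmic singularity and the total variation of $\nu$ on balls of radius $r$ is $O(r)$. In particular $\Psi$, $f$ and $f^2$ belong to $H^1\cap C^0$.

We may assume that $(s,t)\ne(0,0)$. Almost everywhere, $\Psi=fF$ with $|F|=1$, and Lemma \ref{point} gives
\[
|\nabla\Psi|^2=|\nabla f|^2+f^2|\nabla F|^2\le|\nabla f|^2+2e^{2\psi}\big(p\Delta p-|\nabla p|^2\big)+\kappa f^2 .
\]
The function $p$ is smooth on $M$. We integrate by parts and use $e^\psi\nabla p=\nabla f-f\nabla\psi$:
\begin{align*}
2\int_Me^{2\psi}\big(p\Delta p-|\nabla p|^2\big)dA&=-4\int_Me^{2\psi}\,\nabla p\cdot(\nabla p+p\nabla\psi)\,dA\\
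&=-4\int_M|\nabla f|^2dA+2\int_M\nabla(f^2)\cdot\nabla\psi\,dA .
\end{align*}
By \eqref{eq:psi}, the last term equals $\int f^2d\nu-\int_M\kappa f^2dA$. This proves \eqref{eq:energy}.
\end{proof}

\section{A balancing result and the upper bounds}\label{s3}

It remains to choose $s$ and $t$ so that $\Psi$ satisfies the $(a+1)k$ real conditions in \eqref{eq:var}. We solve them in two stages.
\begin{itemize}
\item We group $2k$ of them into $k$ complex quadratic equations. These define a projective variety which is invariant under conjugation.
\item The other $(a-1)k$ conditions are odd under conjugation. The Lefschetz theorem provides an equivariant map from a sphere to the variety, and the Borsuk--Ulam theorem applies on this sphere.
\end{itemize}
We use the Lefschetz hyperplane theorem in the following form \cite[\S7]{Mil}: \emph{if $Y$ is a smooth complex projective variety and $Y'$ a hyperplane section, then for $i<\dim_\CC Y$ every continuous map $(B^i,\partial B^i)\to(Y,Y')$ is homotopic, relative to $\partial B^i$, to a map into $Y'$.} Here $B^i$ is the closed unit ball of $\R^i$. Equivariant uses of this theorem are familiar in real algebraic geometry, see for instance \cite{BW}.

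\begin{lem}\label{balance}
Let $S_1,\dots,S_k$ be symmetric and $A_1,\dots,A_l$ skew-symmetric bilinear forms on $\R^N$, with $k+l<N$. There exist $x,y\in\R^N$, not both zero, such that for all $j\le k$ and $m\le l$
\[
S_j(x,x)=S_j(y,y),\qquad S_j(x,y)=0,\qquad A_m(x,y)=0 .
\]
\end{lem}

\begin{proof}
We extend the forms $S_j$ complex bilinearly, and set
\[
Z_0=\CC\PP^{N-1},\qquad Z_j=\{[z]\in Z_{j-1}:S_j(z,z)=0\}.
\]
The first two groups of equations say that $[x+iy]\in Z_k$. The set $Z_k$ is invariant under conjugation.

Since we can normalize $|x|^2+|y|^2=1$, the conclusion passes to limits of the forms. By Bertini's theorem, for $(S_1,\dots,S_k)$ in a non-empty Zariski open set of complex forms, each $Z_j$ is smooth of dimension $N-1-j$. The real points of this set are dense among real forms, so we may assume that we are in this situation. Under the quadratic Veronese embedding, $Z_j$ is a hyperplane section of $Z_{j-1}$, and $\dim Z_{j-1}\ge N-k>l$. Applying the Lefschetz theorem $k$ times, we see that for $i\le l$ every map $(B^i,\partial B^i)\to(Z_0,Z_k)$ is homotopic, relative to $\partial B^i$, to a map into $Z_k$.

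For $i=0,\dots,l+1$, we construct a continuous map $G_i:B^i\to Z_0$ such that
\[
G_i(\partial B^i)\subset Z_k,\qquad G_i(-v)=\overline{G_i(v)} .
\]
The ball $B^0$ is a point, which we send to any real point of $Z_0$. Suppose that $G_i$ is given, with $i\le l$. Let $K:B^i\times[0,1]\to Z_0$ be a homotopy, relative to $\partial B^i$, from $G_i$ to a map into $Z_k$. The formula
\[
G_{i+1}\big(v,\tau\sqrt{1-|v|^2}\big)=K(v,\tau)
\]
defines a continuous map on the upper half of $B^{i+1}$. It extends $G_i$ and sends the upper hemisphere into $Z_k$. On the lower half we set $G_{i+1}(w)=\overline{G_{i+1}(-w)}$. The two definitions agree on $B^i$, which completes the induction.

The map
\[
\alpha:Z_0\to\R^l,\qquad\alpha([x+iy])=\frac{(A_1(x,y),\dots,A_l(x,y))}{|x|^2+|y|^2}
\]
is well defined, since multiplying $x+iy$ by $\zeta\in\CC$ multiplies the numerator and the denominator by $|\zeta|^2$. It changes sign under conjugation. Thus $\alpha\circ G_{l+1}$ is an odd continuous map from $\Sp^l=\partial B^{l+1}$ to $\R^l$. By the Borsuk--Ulam theorem it has a zero, and so $\alpha$ vanishes at some point of $Z_k$.
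\end{proof}

Theorem \ref{main} and inequality \eqref{eq:YY} are special cases of the next statement.

\begin{thm}\label{bundle}
Let $k\geq1$, and let $L$ be an admissible bundle with $\dim_\R H^0(X,L)\ge a(k+1)$. Then
\[
|\mu|\,\lambda_k(\Om,\mu)\le E(L).
\]
Equality is possible only if $\Om=M$ and $k=1$.
\end{thm}

\begin{proof}
Write $\lambda_k=\lambda_k(\Om,\mu)$, and let $\psi$ be given by Proposition \ref{energy} for $\nu=E(L)\mu/|\mu|$.

\medskip\noindent{\bf The inequality.} For $0\le j\le k-1$, consider the $\R$-bilinear map
\[
B_j:W\times W\to\F,\qquad B_j(s,t)=\int e^\psi\,[s,t]\,u_j\,d\mu .
\]
Since $B_j(t,s)=\overline{B_j(s,t)}$, its real part is symmetric and its $a-1$ imaginary components are skew-symmetric. We have $k+(a-1)k<\dim_\R W$, so Lemma \ref{balance} gives $(s,t)\ne(0,0)$ with
\[
B_j(s,s)=B_j(t,t),\qquad B_j(s,t)=0,\qquad 0\le j\le k-1 .
\]
This means that all the components of $\Psi=e^\psi P_{s,t}$ are orthogonal to $u_0,\dots,u_{k-1}$. With $f=|\Psi|$, inequalities \eqref{eq:var} and \eqref{eq:energy} give
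\begin{equation}\label{eq:deficit}
3\int_M|\nabla f|^2dA+\int_{M\setminus\Om}|\nabla\Psi|^2dA\le\Big(\frac{E(L)}{|\mu|}-\lambda_k\Big)\int f^2d\mu .
\end{equation}
The function $f$ has finitely many zeros and $\mu$ has no atoms, so $\int f^2d\mu>0$. The inequality follows.

\medskip\noindent{\bf Equality implies $\Om=M$.} From now on we assume that $|\mu|\lambda_k=E(L)$. By \eqref{eq:deficit}, $f$ is a positive constant and $\nabla\Psi=0$ almost everywhere outside $\Om$. By Lemma \ref{point}, $\Psi$ is real analytic on the connected surface $X$. It is not constant, because $\int\Psi\,d\mu=0$. Hence $M\setminus\Om$ has empty interior. As $\Om$ is Lipschitz, this gives $\Om=M$.

\medskip\noindent{\bf Equality implies $k=1$.} Let
\[
Q(u)=\int_M|\nabla u|^2dA-\lambda_k\int|u|^2d\mu .
\]
This form is non-negative on the functions orthogonal to $u_0,\dots,u_{k-1}$, and $Q(\Psi)\le0$ by \eqref{eq:energy}. So each component of $\Psi$ is zero or an eigenfunction for $\lambda_k$, that is, it lies in the kernel of $Q$.

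Given $(\dot s,\dot t)\in W^2$, we consider the pair $(s+\epsilon\dot s,t+\epsilon\dot t)$, and denote by $\dot\Psi,\dot f,\dot p$ the derivatives at $\epsilon=0$ of the associated functions. These functions are quadratic polynomials in $\epsilon$. We apply \eqref{eq:energy} to this pair, divide by $\epsilon^2$ and let $\epsilon\to0$. Since $\Psi$ is in the kernel of $Q$ and $f$ is constant, we get
\begin{equation}\label{eq:second}
Q(\dot\Psi)+3\int_M|\nabla\dot f|^2dA\le0 .
\end{equation}
Let $T\subset W^2$ be the real subspace of the pairs $(\dot s,\dot t)$ for which $\dot\Psi$ is orthogonal to $u_0,\dots,u_{k-1}$. Then
\begin{equation}\label{eq:dimT}
\dim T\ge2a(k+1)-(a+1)k=2a+(a-1)k .
\end{equation}
On $T$ we have $Q(\dot\Psi)\ge0$, so $\dot f$ is constant by \eqref{eq:second}. Equivalently, $\dot p=\theta p$ for some real number $\theta$ depending on $(\dot s,\dot t)$. We show that this forces $\dim T\le2a+(a-1)$.

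Let $(r_1,\dots,r_a)$ stand for $(s,t)$ if $\F=\CC$, and for $(s,s^*,t,t^*)$ if $\F=\HH$, so that $p=\sum_m|r_m|^2$. These sections are linearly independent over $\CC$, because $\Psi/f$ is not constant. This is clear if $\F=\CC$. If $\F=\HH$ and they were dependent, their span, which is invariant under $*$ and thus of even dimension, would have a basis $r,r^*$. We have $q_{\zeta r}=q_r\zeta$ for $\zeta\in\CC$, and $q_{r^*}=-q_r\jj$. Hence $q_s=q_rc_1$ and $q_t=q_rc_2$ for some constants $c_1,c_2\in\HH$, and $\Psi/f=H(c_1,c_2)$ would be constant.

We complete $r_1,\dots,r_a$ to a complex basis $(r_n)$ of $W$. In a local holomorphic trivialization, the functions $r_n\overline{r_m}$ are linearly independent. Indeed, a relation $\sum c_{nm}r_n(\zeta)\overline{r_m(\zeta)}=0$ implies, by expansion in power series, that $\sum c_{nm}r_n(\zeta)\overline{r_m(\zeta')}=0$ for independent variables $\zeta,\zeta'$, and then $c_{nm}=0$. For $m\le a$, write $\dot r_m=\sum_nC_{mn}r_n$. The equation $\dot p=\theta p$ becomes
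\[
C_{mn}=0\quad(n>a),\qquad C_{mn}+\overline{C_{nm}}=\theta\,\delta_{mn}\quad(n\le a).
\]
In particular $\dot s$ lies in the span of $r_1,\dots,r_a$, which has real dimension $2a$. If $\dot s=0$, the first $a/2$ rows of $C$ vanish. Then $\theta=0$, the matrix $(C_{mn})_{m,n\le a}$ is skew-Hermitian, and its first $a/2$ columns vanish too. So $\dot t\in i\R t$ if $\F=\CC$, and $\dot t\in i\R t+\CC t^*$ if $\F=\HH$. This leaves $a-1$ real parameters.

Therefore $\dim T\le2a+(a-1)$, and \eqref{eq:dimT} gives $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is orientable of genus $\gamma$, we take any $L$ of degree $k+\gamma$. By the Riemann--Roch theorem, $\dim_\CC H^0(X,L)\ge k+1$.

If $M$ is not orientable, Lemma \ref{exist} gives an admissible $L$ of degree $2k+2-\chi(M)$. The Riemann--Roch theorem on $X$ gives $\dim_\CC H^0(X,L)\ge\deg L+\chi(M)=2k+2$.

In both cases Theorem \ref{bundle} applies, with $E(L)=8\pi(k+1)-4\pi\chi(M)$.
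\end{proof}

\begin{proof}[Proof of \eqref{eq:YY}]
We use the existence theorem of Brill--Noether theory \cite[Ch.~V, Theorem 1.1]{ACGH}: \emph{if $d\ge1$ and $\gamma\ge(k+1)(\gamma-d+k)$, every compact Riemann surface of genus $\gamma$ carries a line bundle of degree $d$ with at least $k+1$ independent holomorphic sections.} The condition holds for $d=k+\gamma-\lfloor\gamma/(k+1)\rfloor$, and we conclude by Theorem \ref{bundle}.
\end{proof}

\section{Further remarks}\label{s4}

\noindent{\bf Sharpness.} The lower bounds come from a well-known gluing principle (see Colbois and El Soufi \cite{CE}). We recall a proof.

\begin{prop}\label{glue}
If $M$ is the connected sum of the closed Riemannian surfaces $M_1,\dots,M_k$, then
\[
\Lambda_k(M)\ge\sum_{i=1}^k|M_i|\,\lambda_1(M_i).
\]
\end{prop}

\begin{proof}
We rescale so that $\lambda_1(M_i)=1$, and fix $\epsilon\in(0,1)$. The Neumann eigenvalues of the complement of a shrinking geodesic disk converge to the eigenvalues of the closed surface \cite{Ann}. By removing a small disk from $M_i$, we thus obtain a surface $U_i$ with area at least $|M_i|-\epsilon$ and first non-zero Neumann eigenvalue at least $1-\epsilon$.

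The surface $M$ is obtained by attaching the $U_i$ to a sphere with $k$ holes. We extend their metrics to a smooth metric $g$ on $M$, and set $U=\bigcup U_i$. Let $\rho_n:M\to(0,1]$ be smooth functions, equal to $1$ on $U$, which tend to $0$ in $L^2(M\setminus U)$. If $u\in H^1(M)$ has mean zero on each $U_i$, the Sobolev--Poincar\'e inequality gives $\|u\|^2_{L^4(M)}\le C\int_M|\nabla u|^2dA$. Hence
\[
\int_Mu^2\rho_n\,dA\le\Big(\frac1{1-\epsilon}+C\|\rho_n\|_{L^2(M\setminus U)}\Big)\int_M|\nabla u|^2dA .
\]
Every subspace of dimension $k+1$ contains a non-zero function of this kind. So $\liminf_n\lambda_k(M,\rho_ng)\ge1-\epsilon$, while the area of $\rho_ng$ is at least $\sum_i|M_i|-k\epsilon$. We conclude by letting $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp} and of \eqref{eq:two}]
The product of the area and the first eigenvalue is $8\pi$ for the round sphere, $12\pi$ for the round projective plane and $8\pi^2/\sqrt3$ for the flat equilateral torus.

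Let $M$ be the connected sum of $h\le k$ projective planes. Proposition \ref{glue}, applied to $h$ projective planes and $k-h$ spheres, gives
\[
\Lambda_k(M)\ge12\pi h+8\pi(k-h)=8\pi k+4\pi h .
\]
By \cite{GL}, for every metric $g$ there are domains $\Om_\epsilon\subset M$, obtained by removing small disks, such that $|\partial\Om_\epsilon|\sigma_k(\Om_\epsilon)\to|M|_g\lambda_k(M,g)$. Thus $\Sigma_k(M)\ge\Lambda_k(M)$. Since $\chi(M)=2-h$, Theorem \ref{main} bounds both suprema by $8\pi k+4\pi h$, and shows that they are not attained for $k\ge2$.

If $M$ is orientable of genus $\gamma\le k$, we use $\gamma$ equilateral tori and $k-\gamma$ spheres. This gives the lower bound in \eqref{eq:two}. The upper bound is \eqref{eq:main}.
\end{proof}

\noindent{\bf A fixed conformal class.} Let $\Lambda_k(M,[g])$ be the supremum over the metrics conformal to $g$. It is proved in \cite{CE} that $\Lambda_k(M,[g])-8\pi k$ is non-negative and non-decreasing in $k$. By Theorem \ref{main}, this sequence is bounded by $4\pi(2-\chi(M))$, so it converges. In particular, \eqref{eq:main} is optimal up to an additive constant in every conformal class of every surface.

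\medskip
\noindent{\bf Potentials of any sign.} No positivity of $\nu$ is needed in Proposition \ref{energy}. This leads to a bound for Schr\"odinger operators.

\begin{prop}
Let $V\in L^\infty(M)$, and let $\eta_0\le\eta_1\le\dots$ be the eigenvalues of $-\Delta-V$. For every $k\geq0$,
\[
|M|\,\eta_k+\int_MV\,dA\le8\pi(k+1)-4\pi\chi(M).
\]
In particular, the number of negative eigenvalues is at least $\frac1{8\pi}\int_MV\,dA+\frac12\chi(M)-1$.
\end{prop}

\begin{proof}
For $k=0$ we test with a constant. For $k\ge1$, take $L$ as in the proof of Theorem \ref{main} and $\nu=(V+\beta)\,dA$, where the constant $\beta$ is chosen so that $\nu(M)=E(L)$. Lemma \ref{balance} gives a non-zero map $\Psi$ which is orthogonal in $L^2(M)$ to the first $k$ eigenfunctions. By \eqref{eq:energy}, $\eta_k\le\beta$, which is the inequality. If there are exactly $k$ negative eigenvalues, then $\eta_k\ge0$, and the last assertion follows.
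\end{proof}

Lower bounds of this form, with non-explicit constants, were obtained in \cite{GNY} for $V\ge0$ and in \cite{GNS} for potentials of any sign.

\medskip
\noindent{\bf A remainder term.} Inequality \eqref{eq:deficit} bounds the deficit from below by the Dirichlet energy of $f$. If $M$ is orientable, $F=\Psi/f$ is a meromorphic function and Lemma \ref{point} is an identity. Away from the zeros of $f$, we then have
\[
-2\Delta\log f=\frac{E(L)}{|\mu|}\,\mu-|\nabla F|^2dA .
\]
So the remainder compares $\mu$ with the energy density of a meromorphic function, through the potential of their difference. It plays the role of the $H^{-1/2}$ distance in \cite{BN} and of the $H^{-1}$ distance in \cite{KNPS}. For $k\ge2$ the function $f$ may be small on a large part of the mass, and we do not deduce a stability theorem from it.

\end{document}
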